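\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ques}{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\bS}{\mathbb S}
\newcommand{\bD}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\uu}{\mathbf u}
\newcommand{\sr}{\mathsf r}
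\newcommand{\se}{\mathsf e}
\newcommand{\ang}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\let\pa\partial \let\na\nabla \let\g\gamma \let\e\varepsilon
\let\al\alpha \let\om\omega \let\D\Delta \let\td\tilde
\let\les\lesssim \let\lea\lessapprox \let\teq\triangleq

\title[Self-similar blowup with $C^k$ velocity]{Asymptotically Self-Similar Blowup for 3D Incompressible Euler with $C^k$ Velocity for Every $k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every integer $k$ and every sufficiently large spatial blowup rate, we construct an exact self-similar blowup solution of the 2D Boussinesq equations in $\R^2$ whose profile is of class $C^k$ and has decaying gradient. We lift this profile to an asymptotically self-similar blowup of the 3D incompressible Euler equations in $\R^3$, from $C^k\cap L^2$ initial velocity with compactly supported vorticity. The self-similar singularities previously constructed for these equations without boundary have velocity less regular than $C^{1,1/3}$. The regularity of the profile comes from a strong Rayleigh--Taylor instability at the origin. A Carleman estimate shows that the principal linear operator is surjective despite this instability. The proof uses no computer assistance.
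\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}

We consider the incompressible Euler equations in $\R^3$,
\begin{equation}\label{eq:euler}
\pa_t\uu+\uu\cdot\na\uu+\na p=0,\qquad \dv\uu=0,
\end{equation}
and the inviscid Boussinesq equations in $\R^2$,
\begin{equation}\label{eq:bous}
\pa_tu+u\cdot\na u+\na p=-\theta e_2,\qquad \pa_t\theta+u\cdot\na\theta=0,\qquad \dv u=0 .
\end{equation}
Away from the symmetry axis, axisymmetric solutions of \eqref{eq:euler} obey \eqref{eq:bous} to leading order, with the centrifugal force in the role of gravity.

Elgindi \cite{E} constructed self-similar blowup for \eqref{eq:euler} with $C^{1,\al}$ velocity and small $\al$, in the axisymmetric class without swirl. Chen \cite{C1,C2} reached every $\al<\frac13$ by lifting the profiles of a 1D model. Shao--Wei--Zhang--Zhang \cite{SWZZ} obtained self-similar blowup in the same range independently; see also Shkoller \cite{Sh} and Bang--Cheskidov \cite{BC} for blowup by other methods. In this class the exponent $\frac13$ cannot be improved \cite{D,SWZ1}. Elgindi--Pasqualotto \cite{EP} found a self-similar scenario for \eqref{eq:bous} in $\R^2$ and for \eqref{eq:euler} with swirl, again with small $\al$. In the presence of a boundary, Chen--Hou proved nearly self-similar blowup from $C^{1,\al}$ data \cite{CH1} and, with computer assistance, from smooth data \cite{CH2}.

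A second line of work builds singularities from cascades of layers \cite{CMZ,CLM}. It has recently produced blowup for \eqref{eq:euler} from smooth data \cite{OAI,ABC}; see \cite{Z} for an exposition, and \cite{SWZ2} and the references there for axisymmetric flows and for \eqref{eq:bous}. These constructions do not yield a self-similar profile.

\subsection{Motivation}
Without a boundary, the known self-similar singularities thus lie below $C^{1,1/3}$, and the more regular singularities have no known profile. Lifting lower-dimensional singularities to Euler or Boussinesq without small $\al$ is the subject of \cite[Question 1]{C1}, and \cite{C2} points to profiles beyond $\frac13$ as a further goal. See \cite{GDA} for a numerical candidate and \cite{CIV} for constraints on profiles.

\begin{ques}\label{ques}
Can \eqref{eq:euler} or \eqref{eq:bous} form a self-similar singularity in the whole space with data and profile more regular than $C^{1,1/3}$? Is there any finite regularity threshold?
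\end{ques}

We show that there is no such threshold.

\subsection{Self-similar profile equation}
Let $\tau=T-t$. The pair
\begin{equation}\label{eq:ansatz}
\bar u=\tau^{\g-1}\bar U(x/\tau^{\g}),\qquad \bar\theta=\tau^{\g-2}\bar\Theta(x/\tau^{\g})
\end{equation}
solves \eqref{eq:bous} if and only if $\dv\bar U=0$ and
\begin{equation}\label{eq:profile}
(\g x+\bar U)\cdot\na\bar U+(1-\g)\bar U+\na \bar P=-\bar\Theta e_2,\qquad
(\g x+\bar U)\cdot\na\bar\Theta+(2-\g)\bar\Theta=0 .
\end{equation}
In the plane we write $\curl u=\pa_2u_1-\pa_1u_2$, $\na^\perp=(\pa_2,-\pa_1)$ and $\bar\Omega=\curl\bar U$.

To compare an axisymmetric solution of \eqref{eq:euler} with \eqref{eq:ansatz}, let $(r,\phi,z)$ be cylindrical coordinates, and let $u^\phi,\om^\phi$ be the angular velocity and vorticity. Given a radius $R$ and a shift $Y(t)$, set
\begin{equation}\label{eq:coord}
x_1=z,\qquad x_2=\frac{r^2-R^2}{2R}-Y(t),\qquad \om^E=-\frac Rr\,\om^\phi,\qquad \theta^E=-\frac{(ru^\phi)^2}{R^3}.
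\end{equation}
When these functions are supported away from the axis, we extend them by zero to $x\in\R^2$.

\subsection{Main results}

\begin{thm}[\bf $C^k$ self-similar profiles]\label{thm:profile}
For every integer $k\ge2$ there is $\g_k$ with the following property. For every $\g\ge\g_k$, equation \eqref{eq:profile} has a solution $(\bar U,\bar\Theta)\in C^k(\R^2)$ with $\na\bar U(0)=\diag(2,-2)$, $\pa_2\bar\Theta(0)>0$, and
\begin{equation}\label{eq:decay}
|\na^n\bar U|\le C\ang x^{1-n-1/\g},\qquad |\na^n\bar\Theta|\le C\ang x^{1-n-2/\g},\qquad 0\le n\le k .
\end{equation}
\end{thm}

\begin{thm}[\bf Asymptotically self-similar blowup]\label{thm:blowup}
Let $k\ge2$ and $\g\ge\g_k$. The profile in Theorem \ref{thm:profile} can be chosen so that the following holds. There is an axisymmetric divergence-free $\uu_0\in H^{k+3}(\R^3)\subset C^k\cap L^2$, with vorticity compactly supported away from the axis, whose solution of \eqref{eq:euler} blows up at a finite time $T$. Moreover, there are $R,c_*>0$ and $Y(t)\to0$ as $t\to T$ such that, in the variables \eqref{eq:coord},
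\begin{equation}\label{eq:conv}
\|\tau\,\om^E(t,\tau^\g\,\cdot)-\bar\Omega\|_{C^k(\R^2)}+\|\tau^2(\na\theta^E)(t,\tau^\g\,\cdot)-\na\bar\Theta\|_{C^k(\R^2)}\le C\tau^{c_*},\qquad 0\le t<T .
\end{equation}
There is also a solution of \eqref{eq:bous} with $u_0,\theta_0\in H^{k+3}(\R^2)$ and $\curl u_0,\theta_0$ compactly supported, for which $(\curl u,\theta)$, translated vertically by some $Y(t)\to0$, satisfies \eqref{eq:conv}.
\end{thm}

\begin{remark}[\bf Scope]
The Euler singularity forms on the circle $r=R$, $z=0$, where the vorticity reaches size $(T-t)^{-2}$. As in \cite{CH2,EP}, its profile solves the Boussinesq profile equation. The profile and the data depend on $k$. We do not obtain $C^\infty$ data, and we do not claim stability.
\end{remark}

\subsection{Ideas of the proof}

\subsubsection*{\bf Regularity from instability}
The linear fields $u=2\tau^{-1}(x_1,-x_2)$, $\theta=\nu^2\tau^{-2}x_2$ solve \eqref{eq:bous} for every $\nu$. For large $\nu$, a plane wave with nearly horizontal wave vector grows on this background roughly like $\tau^{-\nu}$, until the strain turns the wave vector to within an angle $\nu^{-1}$ of the vertical. A wave that is needed at time $T-\tau$ has wavelength $\ell\approx\tau^\g$, so it can start with relative size $\ell^{\nu/\g}$. We take $\nu=\g\log\g$, which gives as many derivatives as we like.

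\subsubsection*{\bf Approximate profile}
For large $\g$, the strain and the stratification vary slowly with $\log|x|$, and each dyadic scale contributes $O(\g^{-1})$ to them. We superpose plane waves, each evolving in the linear flow generated by the longer ones. This reduces to a family of Riccati equations.

\subsubsection*{\bf Surjectivity in place of stability}
Solving for the correction outward from the origin would amplify errors by $e^{c\nu}$. Instead, we write the principal linear operator as $\cA+M-\cB$. Here $\cA$ is the skew-adjoint transport, $M$ is the damping produced by a Sobolev weight, and $\cB$ is the self-adjoint buoyancy operator, whose norm exceeds $M$. The main observation is that positive growth rates \emph{decrease} along the flow. The resulting positive commutator bounds the adjoint from below, uniformly in $\nu$. The one term that competes with it is the shear $\pa_2U_1$. We make the shear a small multiple of $\g^{-1}$ by spreading the waves over many directions.

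\subsubsection*{\bf Related constructions}
The slow radial variable is due to Elgindi \cite{E}. The geometry, with an unstable stratification at a hyperbolic point, is that of Elgindi--Pasqualotto \cite{EP}. Plane waves on linear flows are classical \cite{CC}. Using their exponential growth to gain regularity, and leaving the initial data free when solving for corrections, are ideas from the cascade constructions \cite{CLM,OAI,ABC,SWZ2}. Solvability by duality from a commutator estimate goes back to H\"ormander \cite{H}. The passage from Boussinesq to Euler follows the strategy of \cite{EJ,CH1,EP}.

\subsection{Organization and notations}
Section \ref{sec:fix} formulates the fixed point problem. Sections \ref{sec:app}--\ref{sec:source} prove the estimates for it and Theorem \ref{thm:profile}. Sections \ref{sec:time}--\ref{sec:lift} prove Theorem \ref{thm:blowup}. Appendix \ref{app} collects commutator estimates.

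In Sections \ref{sec:fix}--\ref{sec:source} and the appendix, $C$ depends only on $k$. The constants in $\les$ and $O(\cdot)$ may also depend on the parameter $\Lambda$ below, but not on $\g$. We write $\lea$ if a power of $\log\g$ is allowed as well, and $o(1)$ refers to $\g\to\infty$.

Let $\phi_0$ be a smooth radial cutoff equal to $1$ on the unit ball $B_1$ and supported in $B_2$. Put $S_j=\phi_0(2^{-j}D)$ and $\D_j=S_j-S_{j-1}$ for $j\in\mathbb Z$. The slow variables are
\[
\rho_x\teq\g^{-1}\log|x|,\qquad \rho_\xi\teq-\g^{-1}\log|\xi|,\qquad \rho_j\teq-j\g^{-1}\log2 .
\]
A subscript $j$ on a function of $\rho$ denotes its value at $\rho_j$.

\section{Fixed point problem for the profile}\label{sec:fix}

\subsection{Parameters, rescaling and weights}
Fix an even integer $m\ge k+3$, and set $K=m+8$ and $\eta=10^{-4}K^{-1}$. We take $\Lambda\ge10^5$ large depending on $k$, and then $\g$ large. Define
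\[
\nu=\g\log\g,\qquad \e=\nu^{-1},\qquad \delta=\g^{-3/2}\log\g,\qquad \rho_*=\log\log\g,\qquad \sigma=2-\tfrac2{3\g}.
\]
We look for a profile of the form
\begin{equation}\label{eq:rescale}
(\bar U_1,\bar U_2,\bar\Theta)(x)=(\nu U_1,U_2,\nu^2\Theta)(\e x_1,x_2),\qquad \Phi\teq(U_1,U_2,\Theta).
\end{equation}
We impose that $U_1$ is odd in $x_1$ and even in $x_2$, and that $U_2,\Theta$ are even in $x_1$ and odd in $x_2$.

For $F\in\R^3$ and $h>0$ let $|F|_h^2=F_1^2+\e^2F_2^2+h^{-2}F_3^2$, and for fields let $\|F\|_h^2=\int|F|_h^2$. When $h\equiv1$ we write $\|F\|$ for this norm and $\ang{\cdot,\cdot}$ for its inner product. Let $\cH$ be the subspace of $L^2$ where $\pa_1F_1+\pa_2F_2=0$. The orthogonal projection $\PP$ onto $\cH$ is a Fourier multiplier. Equation \eqref{eq:profile} becomes
\begin{equation}\label{eq:R}
\begin{gathered}
\cR(\Phi)\teq\PP\big[(\g x+U)\cdot\na\Phi+\mathsf N\Phi\big]=0,\\
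\mathsf N\Phi\teq\big((1-\g)U_1,\ (1-\g)U_2+\nu^2\Theta,\ (2-\g)\Theta\big).
\end{gathered}
\end{equation}

Choose a smooth nonincreasing function $M(\rho)$, independent of $\g$ for $\rho\ge0$, with
\begin{equation}\label{eq:M}
\begin{gathered}
M=(K-2)\g+1\ \text{ near }-\infty,\qquad M(\Lambda)=\Lambda,\qquad M=\tfrac13\ \text{ near }+\infty,\\
|(\log M)'|\le10^{-2},\qquad |\pa_\rho^n\log M|\le C_n\quad(n\ge2).
\end{gathered}
\end{equation}
Set
\[
\varpi(\rho)=\exp\int_\rho^0(M-1),\qquad w(\xi)=|\xi|^2\varpi(\rho_\xi),\qquad w_j=2^{2j}\varpi_j .
\]
We also write $M$ and $w$ for the Fourier multipliers $M(\rho_\xi)$ and $w(\xi)$. We have $\varpi\asymp e^{2\rho/3}$ for $\rho\ge0$, and $\varpi\gtrsim e^{|\rho|}M$ for $\rho\le0$. For fixed $\g$, the norm $\|wf\|_2$ is equivalent to that of $\dot H^\sigma\cap\dot H^K$. We normalize elements of this space by $f(0)=0$. The weight is designed so that
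\begin{equation}\label{eq:damp}
w(\g x\cdot\na+1-\g)=(\g x\cdot\na+\g+M)w .
\end{equation}

\subsection{Construction of the approximate profile}
Fix $\varphi\in C_c^\infty(0,\infty)$ with $0\le\varphi\le\eta$ and $\int\varphi\,\frac{d\mu}\mu=2$. Let $\bS$ be the set of triples $(Q,\al,\beta)$ of functions of $\rho\in\R$ such that
\begin{itemize}
\item $Q(-\infty)=0$, $Q(\infty)=2$ and $0\le Q'\le C_0e^{-|\rho|}$, with $C_0$ fixed in Lemma \ref{lem:ric};
\item $\al,\beta$ are $1$-Lipschitz, bounded by $\g^{-1/2}$, and supported in $|\rho|\le\rho_*+1$.
\end{itemize}
This set is convex, and compact in the uniform norm. For such a triple define
\[
A=2-Q+\al,\quad \lambda=e^{\int_0^\rho A},\quad E=\lambda e^{-2\rho},\quad G=E(1+\beta),\quad H=e^{-\frac12\int_0^\rho Q}.
\]
The functions $A$ and $G$ will be the strain and the stratification at scale $\rho$. We also put
\begin{equation}\label{eq:ah}
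a(x)=2-Q(\rho_x),\qquad h(x)=H(\rho_x),\qquad h_0(x)=\ang x^{-1/\g}.
\end{equation}
Then $E=H^2e^{\int_0^\rho\al}$, $C^{-1}h_0\le h\le Ch_0$, $0\le a\le Ch$, and $\g x\cdot\na\log h=\frac a2-1$.

For amplitudes $b,g$ depending on $\rho=\rho_\xi$ and $\kappa=|\xi_1/\xi_2|$, consider
\begin{equation}\label{eq:wave}
\Phi^0(x)=\frac1\g\int_{\R^2}\sin(x\cdot\xi)\Big(\frac b{\xi_1},-\frac b{\xi_2},\frac g{\xi_2}\Big)\frac{d\xi}{4|\xi_1\xi_2|}.
\end{equation}
It has the required parities, and $\dv U^0=0$. On each quadrant $\frac{d\xi}{\g|\xi_1\xi_2|}=d\rho\,\frac{d\kappa}\kappa$. Regard $A,G$ as Fourier multipliers, let $\mathsf J=\diag(1,-1)$, and introduce the frozen operator
\[
\cR_{\rm fr}\Phi^0\teq\PP\big[\g x\cdot\na\Phi^0+\mathsf N\Phi^0+A(\mathsf Jx\cdot\na\Phi^0)+(A\mathsf JU^0,\,GU^0_2)\big].
\]
The measure in \eqref{eq:wave} is invariant under diagonal dilations. Hence the two transport terms act on the vector amplitude as $X=-(\g+A)\xi_1\pa_{\xi_1}-(\g-A)\xi_2\pa_{\xi_2}$, and
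\[
X\kappa=-2A\kappa,\qquad X\rho_\xi=1+\g^{-1}A\,(\xi_1^2-\xi_2^2)|\xi|^{-2}.
\]
Write $'=\pa_\rho-2A\kappa\pa_\kappa$ and $J=\kappa^{-1}+\e^2\kappa$. Projecting the velocity on $(\xi_1^{-1},-\xi_2^{-1})$, we find that if
\begin{equation}\label{eq:amp}
g'=(A-2)g+Gb,\qquad (Jb)'+Jb=\kappa g,
\end{equation}
then
\begin{equation}\label{eq:Rfr}
\cR_{\rm fr}\Phi^0\text{ is given by \eqref{eq:wave} with the amplitudes }\ \g^{-1}A\,\frac{\kappa^2-1}{\kappa^2+1}\,\pa_\rho(b,g).
\end{equation}
The characteristics of \eqref{eq:amp} are $\kappa=\mu\lambda^{-2}$. Along them we set
\[
g=\varphi(\mu)Eq,\qquad b=\varphi(\mu)\,\sr\,yq,\qquad \sr=\frac{\sqrt E\,\kappa}{\sqrt{1+\e^2\kappa^2}} .
\]
Substitution shows that \eqref{eq:amp} holds if
\begin{equation}\label{eq:ric}
y'=\sr\big(1-(1+\beta)y^2\big)-A\Big(\frac{1-\e^2\kappa^2}{1+\e^2\kappa^2}-\frac12\Big)y,\qquad q=\exp\Big(-\int_\rho^\infty(1+\beta)\sr y\Big).
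\end{equation}

\begin{lem}[\bf Growing waves]\label{lem:ric}
For $\mu\in\supp\varphi$, equation \eqref{eq:ric} has a unique solution with $y\in[\frac12,\frac32]$ near $-\infty$. It depends continuously on $(Q,\al,\beta)$, satisfies $0<y\le2$ on $\R$, and
\begin{equation}\label{eq:q}
q(\rho)\le C\exp\Big(-\frac15\int_\rho^0\min(\mu e^{|t|},\nu)\,dt\Big),\qquad\rho\le0 .
\end{equation}
For a suitable $C_0=C_0(\varphi)$, the function $Q_*\teq\int q\,\varphi\frac{d\mu}\mu$ satisfies the conditions imposed on $Q$.
\end{lem}

\begin{proof}
We use only $0\le Q\le2$ and $\|\al\|_{L^1\cap L^\infty}+\|\beta\|_\infty=o(1)$, so no constant depends on $C_0$. Since $\sqrt E\kappa=\mu\lambda^{-3/2}e^{-\rho}$, we have
\[
\sr\le2\mu e^{-\rho}\quad(\rho\ge0),\qquad \tfrac12\min(\mu e^{|\rho|},\nu)\le\sr\le2\mu e^{4|\rho|}\quad(\rho\le0).
\]
Thus $\sr\ge100$ for $\rho\le-C$. There the interval $[\frac12,\frac32]$ is forward invariant, and two solutions in it approach each other at rate at least $\sr/2$. This gives existence, uniqueness, continuity and \eqref{eq:q}. The solution stays positive.

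Suppose $y\ge\frac32$. If $\e^2\kappa^2>\frac13$, then $\rho<0$ and $\sr\ge\nu/3$, so $y'<0$. Otherwise the last bracket in the equation for $y$ lies in $[0,\frac12]$, so $y'\le|\al|y$. Hence $y\le2$. Finally $0\le q'\le3\sr q\le C(\varphi)e^{-|\rho|}$.
\end{proof}

\subsection{The correction and the matching conditions}
We seek $\Phi=\Phi^0+\td\Phi$. Let $\bD$ be the set of $\td\Phi=(\td U,\td\Theta)\in\dot H^\sigma\cap\dot H^K$, with the above parities and $\dv\td U=0$, such that for all $0<r_1<r_2$
\begin{equation}\label{eq:ball}
\|w\td\Phi\|_{h_0}+\|h_0M^{-1}w\td U_2\|_2\le\delta,\qquad
\int_{r_1<|x|<r_2}|w\td\Phi|_{h_0}^2\le\delta^2\log\g\,\log\frac{r_2}{r_1}.
\end{equation}
With the weak topology, $\bD$ is convex, compact and metrizable.

The correction contributes
\[
\td a(\rho)=\big(\phi_0(e^{\g\rho}D)\pa_1\td U_1\big)(0),\qquad \td G(\rho)=\big(\phi_0(e^{\g\rho}D)\pa_2\td\Theta\big)(0)
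\]
to the strain and the stratification at scale $\rho$. If $Q_*=Q$, the waves longer than $e^{\g\rho}$ contribute
\[
\int_\rho^\infty\!\!\int b\,\frac{d\kappa}\kappa\,d\rho=\int_\rho^\infty\frac{Q'}{1+\beta},\qquad
\int_\rho^\infty\!\!\int g\,\frac{d\kappa}\kappa\,d\rho=\int_\rho^\infty QE=E+\int_\rho^\infty\al E ,
\]
where we used $E'=(\al-Q)E$. The totals are therefore $2-Q+\al_*$ and $E(1+\beta_*)$, with
\begin{equation}\label{eq:star}
\al_*\teq\td a-\int_\rho^\infty\frac{\beta Q'}{1+\beta},\qquad \beta_*\teq E^{-1}\Big(\td G+\int_\rho^\infty\al E\Big).
\end{equation}
Let $0\le\chi_*\le1$ equal $1$ on $|\rho|\le\rho_*$, be supported in $|\rho|\le\rho_*+1$, and have uniformly bounded derivatives. Let $[\,\cdot\,]$ denote truncation to $[-\g^{-1/2},\g^{-1/2}]$. Define
\[
\cF_1(Q,\al,\beta,\td\Phi)=\big(Q_*,[\chi_*\al_*],[\chi_*\beta_*]\big).
\]
By Lemma \ref{lem:ric} and \eqref{eq:tilde} below, $\cF_1$ maps $\bS\times\bD$ continuously into $\bS$. We call a point of $\bS\times\bD$ \emph{matched} if $\cF_1=(Q,\al,\beta)$ there. The matched points form a closed set. It is nonempty, by Schauder's theorem applied with $\td\Phi=0$.

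\subsection{Fixed point map}
At a matched point put $\Phi=\Phi^0+\td\Phi$ and $V=\g x+U$, and define
\begin{equation}\label{eq:ops}
\begin{gathered}
\cD=V\cdot\na+\g,\qquad \cA=\PP\cD,\qquad \cB z=-\PP(0,\nu^2hz_3,hz_2),\qquad \cL=\cA+M-\cB,\\
\cT F=(wF_1,wF_2,h^{-1}wF_3),\qquad f=\cL\cT\td\Phi-\cT\cR(\Phi).
\end{gathered}
\end{equation}
Such identities are understood by multiplying the third component by $h$ and testing against Schwartz functions with spectrum away from $0$. The construction rests on two estimates.

\begin{thm}[\bf Solvability]\label{thm:solve}
At a matched point, for every $F\in\cH$ there is $z\in\cH$ with $\cL z=F$ and
\[
\|z\|+\|hM^{-1}z_2\|_2\le C\|M^{-1/2}F\|,\qquad
\int_{r_1<|x|<r_2}|z|_1^2\le C\|M^{-1/2}F\|^2\log\g\,\log\frac{r_2}{r_1}.
\]
\end{thm}

\begin{thm}[\bf Size of the source]\label{thm:source}
At a matched point, $f\in\cH$ and $\|M^{-1/2}f\|\le(C\Lambda^{-1/2}+o(1))\delta$.
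\end{thm}

We use the Kakutani--Fan--Glicksberg theorem \cite{Gl}: a map with closed graph from a nonempty compact convex subset of a locally convex space to its nonempty convex subsets has a fixed point.

\begin{thm}[\bf Existence of a fixed point]\label{thm:fix}
There is a matched point for which \eqref{eq:rescale} solves \eqref{eq:profile}.
\end{thm}

\begin{proof}
For a matched point $p$ let $\cF_2(p)=\{\Psi\in\bD:\cL\cT\Psi=f\}$. This set is convex. It is nonempty for large $\Lambda,\g$ by Theorems \ref{thm:solve} and \ref{thm:source}, since we may average a solution over the two reflections. Along a convergent sequence of matched points, $h$ and $x\cdot\na\log h$ converge uniformly, and $\Phi$ converges in $C^1_{\rm loc}$ with uniformly bounded gradient. So $\cF_2$ has closed graph.

Fix a metric on $\bS\times\bD$. For a general $p$, let $\cF_2(p)$ be the closed convex hull of the sets $\cF_2(p')$, where $p'$ runs over the matched points nearest to $p$. By compactness the graph remains closed. Thus $\cF_1\times\cF_2$ has a fixed point. It is matched, and $\cR(\Phi)=0$ modulo polynomials. Since $\Phi\in\dot H^\sigma\cap\dot H^K$ by \eqref{eq:W} below, the bracket in \eqref{eq:R} is $o(|x|)$. Hence the polynomial error in the vorticity equation is zero. The error in the equation for $\Theta$ is constant, and it vanishes by parity.
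\end{proof}

\section{Estimates of the approximate profile}\label{sec:app}

\subsection{The correction}
Let $\td\Phi\in\bD$. By Lemma \ref{lem:LP} there are $c_j\ge0$ with $\sum c_j^2\le C$ and
\begin{equation}\label{eq:R1}
\|\D_j\td\Phi\|_h+M_j^{-1}\|h\D_j\td U_2\|_2\le\delta c_jw_j^{-1}.
\end{equation}
The second condition in \eqref{eq:ball} gives
\[
\int\ang{2^j(x-x')}^{-4}|w\td\Phi(x')|_{h_0}^2\,dx'\les\delta^2\log\g\,\ang{2^jx}^{-1}.
\]
Write $\D_j\td\Phi$ as a convolution at scale $2^{-j}$ and apply Cauchy--Schwarz. As $|x\cdot\na\log h|\le\g^{-1}$, we obtain for $0\le n\le2$
\begin{align}
|\na^n\D_j\td\Phi|_{H_j}&\les\delta\,2^{(n-1)j}\varpi_j^{-1}\min\big(c_j,\ \log\g\,\ang{2^jx}^{-1/2}\big),\label{eq:R2}\\
|\na^n\D_j\td U_2|&\les\delta c_j2^{(n-1)j}H_j^{-1/3}\ang{2^jx}.\label{eq:R3}
\end{align}
In \eqref{eq:R3} we used $M/\varpi\les H^{2/3}$. Summing \eqref{eq:R2} by Cauchy--Schwarz gives
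\begin{equation}\label{eq:tilde}
|\td a|+H^{-1}|\td G|\les\sqrt\g\,\delta H^{2/3},\qquad |\pa_\rho^n\td a|+|\pa_\rho^n\td G|\les_n\g^n\delta\quad(n\ge1).
\end{equation}
For the rest of this section we fix a matched point.

\begin{lem}[\bf Matching errors]\label{lem:match}
We have $|\al_*|\les\sqrt\g\,\delta H^{2/3}$ and $|\beta_*|\les\sqrt\g\,\delta\rho_*H^{-1/3}$. In particular $\al=\chi_*\al_*$, $\beta=\chi_*\beta_*$, and $|\al|+|\beta|\lea\g^{-1}$.
\end{lem}

\begin{proof}
Let $Z=e^{-|\rho|/3}|\beta|$. By \eqref{eq:star} and \eqref{eq:tilde},
\[
|\al_*|\les\sqrt\g\,\delta H^{2/3}+\int_\rho^\infty Ze^{-2|t|/3}dt,\qquad |\beta_*|\les\sqrt\g\,\delta H^{-1/3}+\int_\rho^\infty|\al| .
\]
Since $|\al|\le|\al_*|$ and $|\beta|\le|\beta_*|$, it follows that $Z(\rho)\les\sqrt\g\,\delta+\int_\rho^\infty Z\ang te^{-2|t|/3}dt$. Gronwall's inequality gives $Z\les\sqrt\g\,\delta$. Insert this above and use the support of $\al$.
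\end{proof}

\subsection{The waves}
Let $\se(\rho)=e^{-|\rho|/3}/\varpi(\rho)$, so that $\se\les e^{-|\rho|}$. We say that an amplitude $b$ \emph{has size} $\se$ if $\kappa\gtrsim1$ on its support and
\[
|(\g^{-1}\pa_\rho)^i(\kappa\pa_\kappa)^nb|\les\kappa^{-20}\se(\rho),\qquad i+n\le10 .
\]

\begin{lem}[\bf Symbol bounds]\label{lem:symbol}
We have $|\pa_\rho^n(A,\beta)|\les\g^{n-1}$ for $1\le n\le12$. The amplitudes $b,\pa_\rho b$ have size $\se$, and $g,\pa_\rho g$ have size $H\se$. Consequently, for $0\le n\le2$,
\begin{equation}\label{eq:W}
|\na^n\D_jU^0|+H_j^{-1}|\na^n\D_j\Theta^0|\les\g^{-1}\se_j2^{(n-1)j}\ang{2^jx}^{-8}.
\end{equation}
\end{lem}

\begin{proof}
Differentiate \eqref{eq:ric} repeatedly in $\log\mu$. Near $-\infty$ the resulting linear equations have damping at least $\sr/2$ and sources $O(\sr)$. Near $+\infty$ their coefficients are integrable. Hence the $\log\mu$-derivatives of $y$ are bounded, and $|(\mu\pa_\mu)^nq|\les q(1+\int_\rho^\infty\sr)^n$.

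Derivatives in $\rho$ are read off inductively from \eqref{eq:ric}, from $Q=Q_*$, and from \eqref{eq:star}, using \eqref{eq:tilde}. This gives the bound on $A,\beta$. For $\rho\ge0$, where $\kappa\asymp1$, it bounds the required derivatives of $b$ by $e^{-\rho}$ and those of $g$ by $e^{-2\rho}$. For $\rho\le0$, where $1\les\kappa\les e^{4|\rho|}$, it bounds both by $e^{C|\rho|}\sup_\mu q$. Now $M(\rho)\les\min(e^{|\rho|/100},\g)$ and $\nu/\g\to\infty$. So \eqref{eq:q} gives $e^{C|\rho|}q\les\varpi^{-1}$ for any fixed $C$. Estimate \eqref{eq:W} follows by integrating by parts in \eqref{eq:wave}.
\end{proof}

\subsection{The coefficients}
Given $x\ne0$ and $j\le\infty$, let $l$ be the largest integer with $l\le j$ and $2^l|x|\le1$. Note that $H_l\le h(x)$.

\begin{lem}[\bf Strain, stratification and shear]\label{lem:coef}
For $\Phi=\Phi^0+\td\Phi$ we have
\begin{equation}\label{eq:coef}
\begin{aligned}
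|\pa_1S_jU_1-2+Q_l|&\lea\g^{-1},& |\pa_2S_jU_1|&\les\g^{-1}h^{2/3},\\
|\pa_1S_jU_2|+|\na\D_jU|&\lea\g^{-1/2},\qquad& |\na S_j\Theta-H_l^2e_2|&\lea\g^{-1}h^{5/3},
\end{aligned}
\end{equation}
and $|\na\Phi|\les h^{2/3}$. Moreover,
\begin{equation}\label{eq:shear}
|\pa_2U_1|\le10\,\eta\,\g^{-1}(h+\e).
\end{equation}
\end{lem}

\begin{proof}
We write
\[
\na S_j\Phi(x)-\na S_l\Phi(0)=\sum_{i\le l}\big(\na\D_i\Phi(x)-\na\D_i\Phi(0)\big)+\sum_{l<i\le j}\na\D_i\Phi(x).
\]
By \eqref{eq:R2} and \eqref{eq:W}, the terms decay geometrically in $|i-l|$. The contributions of $U^0$ and $H_l^{-1}\Theta^0$ are $\les\g^{-1}H_l$. Those of $\td U_1$, $\e\td U_2$ and $H_l^{-1}\td\Theta$ are $\lea\g^{-3/2}H_l^{2/3}$. At the origin, $\pa_2S_lU_1$, $\pa_1S_lU_2$ and $\pa_1S_l\Theta$ vanish by parity. The derivation of \eqref{eq:star} gives
\begin{equation}\label{eq:origin}
\pa_1S_lU_1(0)=(2-Q+\al_*)_l+O(\g^{-1}\se_l),\qquad \pa_2S_l\Theta(0)=(E(1+\beta_*))_l+O(\g^{-1}H_l\se_l).
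\end{equation}
With Lemma \ref{lem:match}, this proves everything except \eqref{eq:shear}. The same argument shows
\[
|\pa_2\td U_1|\lea\g^{-3/2}h^{2/3}\le\g^{-3/2}\nu^{1/3}(h+\e)=o(\g^{-1})(h+\e).
\]

For the waves, let $(n_1,n_2)=(\kappa,1)/\sqrt{1+\kappa^2}$. Summing over the quadrants in \eqref{eq:wave},
\[
\pa_2U_1^0(x)=-\frac1\g\int_0^\infty\!\!\int_0^\infty\frac{b(-\g^{-1}\log t,\kappa)}\kappa\,\sin(tn_1x_1)\sin(tn_2x_2)\,\frac{dt}t\frac{d\kappa}\kappa .
\]
Replace the first argument of $b$ by $\rho_x$, and let $2^{-l}\asymp|x|$. Since $\pa_\rho b$ has size $\se$, the dyadic piece $t\asymp2^i$ changes by $O(\g^{-2}2^{-|i-l|/2}h)$. After the replacement, the $t$-integral is a Frullani integral and equals $\frac12\log\big|\frac{\kappa x_1+x_2}{\kappa x_1-x_2}\big|$. Its $L^1(d\kappa/\kappa)$ norm is at most $\pi^2/4$. Since $b/\kappa\le2\eta\sqrt E\le3\eta H$, we get $|\pa_2U_1^0|\le8\eta\g^{-1}h+O(\g^{-2}h)$.
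\end{proof}

\section{A Carleman estimate}\label{sec:carl}

We prove the estimate in a form that also serves in Section \ref{sec:time}. Let $a$ be as in \eqref{eq:ah}, and let $M$ satisfy \eqref{eq:M}, possibly with $m$ in place of $K$. Let $h>0$ and $\zeta$ be radial, with
\begin{equation}\label{eq:H1}
\begin{gathered}
\g x\cdot\na\log h=\tfrac a2-1+\zeta,\qquad a\le Ch\le C^2,\\
0\le\zeta\le1,\qquad|\g x\cdot\na\zeta|\le10^{-2},\qquad h\le\g^{-3}\text{ on }\supp\zeta .
\end{gathered}
\end{equation}
Let $U$ be divergence-free, with $U(0)=0$ and
\begin{equation}\label{eq:H2}
|\pa_1U_1-a|\le\g^{-2/3},\qquad|\pa_2U_1|\le20\eta\g^{-1}(h+\e),\qquad|\pa_1U_2|\le\g^{-1/3}.
\end{equation}
By Lemma \ref{lem:coef}, these hypotheses hold at a matched point with $\zeta=0$. Define $\cD,\cA,\cB$ by \eqref{eq:ops}, let $\zeta$ act on the third component only, and put
\[
\cS=M+\zeta-\cB,\qquad\cL=\cA+\cS .
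\]
The operator $\cS$ is self-adjoint on $\cH$, of norm at most $C\nu$. The operator $\cD$ is skew-adjoint on $L^2$, since $\dv V=2\g$. For $z\in\cH$ set $Nz=(z_1\pa_1U+z_2\pa_2U,\,0)$. On the first two components $\cD-N$ is a Lie derivative plus a constant, so it generates a group that preserves $\cH$. Hence $\cA=\cD-(1-\PP)N$ is skew-adjoint on $\cH$, with domain $\{z\in\cH:\cD z\in L^2\}$.

\begin{prop}[\bf Carleman estimate]\label{prop:carl}
For $z$ in the domain of $\cA$,
\begin{equation}\label{eq:carl}
\|\cA z\|^2+\|M^{1/2}z\|^2\le20\|\cL^*z\|^2,\qquad\|\cS z\|\le C\big(\|\cL z\|+\|M^{1/2}z\|\big).
\end{equation}
\end{prop}

\begin{proof}
Let $B=\cB z$ and $X=\|M^{1/2}z\|$, so that $B_3=-hz_2$ and $\|z\|^2\le3X^2$.

\smallskip\noindent{\bf The commutator with $\cB$.}
Since $\cD z-Nz\in\cH$, we may drop the projection when pairing it with $B$. Therefore
\begin{align*}
\ang{\cA z,B}&=\int(V\cdot\na h)z_2z_3+\int hz_3(Nz)_2+\ang{Nz,B}\\
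&=\int(\pa_1U_1-V\cdot\na\log h)z_3B_3+\pa_1U_1\,z_1B_1\\
&\qquad+\int\pa_2U_1\,z_2B_1-\e^2\pa_1U_1\,z_2B_2+\pa_1U_2\,z_1(hz_3+\e^2B_2).
\end{align*}
The coefficient of $z_3B_3$ is $1+\frac a2-\zeta+O(\g^{-2/3})$. We also have the identity $\int z_3B_3=\frac12\ang{z,B}$. In the remaining terms we use \eqref{eq:H2} together with $h|z_2|=|B_3|$, $a|z_2|\le C|B_3|$ and $\zeta|B_3|\le\g^{-1}\e|z_2|$. Since $\e=o(\g^{-1})$, Young's inequality gives
\begin{equation}\label{eq:comm}
\big|\ang{\cA z,B}-\ang{\mathsf Cz,B}\big|\le12\eta\g^{-1}\|B\|^2+o(1)\|z\|^2,\qquad\mathsf C\teq\tfrac12+\diag(a,0,\tfrac a2).
\end{equation}
Now $\|B\|^2\le2\|\cS z\|^2+2K\g X^2$ and $\eta K=10^{-4}$. So the right side of \eqref{eq:comm} is at most $0.003(X^2+\|\cS z\|^2)$. This is where the small shear is needed.

\smallskip\noindent{\bf The commutator with the damping.}
By \eqref{eq:M} and Lemma \ref{lem:comm},
\[
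|\ang{\cA z,Mz}|=|\ang{[M^{1/2},\cD]z,M^{1/2}z}|\le(0.005+o(1))X^2 .
\]
By \eqref{eq:H1}, $|\ang{\cA z,\zeta z}|\le(0.015+o(1))X^2$. Substituting $B=(M+\zeta)z-\cS z$ in \eqref{eq:comm}, we arrive at
\begin{equation}\label{eq:key}
\big|\ang{\cA z,\cS z}-\ang{\mathsf Cz,\cS z}+\ang{\mathsf Cz,(M+\zeta)z}\big|\le0.03(X^2+\|\cS z\|^2).
\end{equation}

\smallskip\noindent{\bf Conclusion.}
By Lemma \ref{lem:comm}, $\|[M^{1/2},\mathsf C]\|=o(1)$. Hence
\[
(\tfrac12-o(1))X^2\le\ang{\mathsf Cz,(M+\zeta)z}\le CX^2 .
\]
Next we claim that
\begin{equation}\label{eq:aM}
\|aM^{-1/2}\|_{L^2\to L^2}\le3\Lambda^{-1/2}.
\end{equation}
Indeed, the frequencies $\rho_\xi\le\Lambda$ contribute at most $2\Lambda^{-1/2}$, and the region $\rho_x\ge\Lambda-1$ at most $Ce^{-\Lambda}$. What is left is supported in $|x|\le e^{\g(\Lambda-1)}$, $|\xi|\le e^{-\g\Lambda}$, and has Hilbert--Schmidt norm $O(e^{-\g})$.

It follows that $\|\mathsf Cz\|\le(\frac{\sqrt3}2+3\Lambda^{-1/2})X\le0.88X$. By \eqref{eq:key},
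\begin{align*}
\|\cL^*z\|^2&=\|\cA z\|^2+\|\cS z\|^2-2\ang{\cA z,\cS z}\\
&\ge\|\cA z\|^2+0.93(X^2+\|\cS z\|^2)-1.76X\|\cS z\|\ge\|\cA z\|^2+0.05X^2 .
\end{align*}
The same bounds give $\|\cL z\|^2\ge\|\cS z\|^2+2\ang{\cA z,\cS z}\ge\frac12\|\cS z\|^2-CX^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:solve}]
By \eqref{eq:carl}, the functional $\cL^*z'\mapsto\ang{F,z'}$ has norm at most $5\|M^{-1/2}F\|$. The Riesz theorem gives $z$ in the domain of $\cL$ with $\cL z=F$ and $\|z\|\le5\|M^{-1/2}F\|$.

By Lemma \ref{lem:comm}, $\|[\cA,M^{-1}]\|\le C$ and $\|[\cB,M^{-1}]\|\le C\nu\g^{-2}$. Applying the second estimate in \eqref{eq:carl} to $M^{-1}z$, we get
\[
\|hM^{-1}z_2\|_2\le\|\cB M^{-1}z\|\le\|z\|+\|\cS M^{-1}z\|\le C\|M^{-1/2}F\| .
\]
Finally, $\dv(Vz_i^2)=2z_i\cD z_i$ and $V\cdot x\ge\frac\g2|x|^2$. Hence $\frac\g2r\int_{|x|=r}|z|_1^2\le2\|z\|\|\cD z\|$ for almost every $r$. Since $\|\cD z\|\le\|F\|+C\nu\|z\|\le C\nu\|M^{-1/2}F\|$, integration in $r$ completes the proof.
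\end{proof}

\section{Estimates of the fixed point map}\label{sec:source}

In this section we prove Theorem \ref{thm:source}, and then Theorem \ref{thm:profile}.

\subsection{Decomposition of the source}
Let $z=\cT\td\Phi$ and $\mathsf h=\diag(1,1,h)$. In the telescoping sum
\[
U\cdot\na\Phi=\sum\nolimits_j\big(S_jU\cdot\na\D_j\Phi+\D_jU\cdot\na S_{j-1}\Phi\big)
\]
we split the factors under $\D_j$ into waves and correction. Using \eqref{eq:damp}, we obtain
\[
-f=\cT\cR^0+\PP\,\mathsf h^{-1}(I_1+I_2)+(0,0,I_3),
\]
where
\begin{align*}
\cR^0&=\PP\Big[\g x\cdot\na\Phi^0+\mathsf N\Phi^0+\sum\nolimits_j\big(S_jU\cdot\na\D_j\Phi^0+\D_jU^0\cdot\na S_{j-1}\Phi\big)\Big],\\
I_1&=w\sum\nolimits_jS_jU\cdot\na\D_j\td\Phi-U\cdot\na w\td\Phi,\\
I_2&=w\sum\nolimits_j\D_j\td U\cdot\na S_{j-1}\Phi-(0,0,h^2z_2),\\
I_3&=(\tfrac a2+U\cdot\na\log h)z_3+(h^{-1}Mh-M)z_3 .
\end{align*}
By Lemma \ref{lem:comm}, $\|M^{-1/2}-h^{-1}M^{-1/2}h\|\le C\g^{-2}$, while $M^{-1/2}\ge(K\g)^{-1/2}$. Therefore $\|M^{-1/2}\mathsf h^{-1}F\|\le2\|M^{-1/2}F\|_h$, and we may use Lemma \ref{lem:LP}. In particular,
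\begin{equation}\label{eq:sum}
\Big\|M^{-1/2}\cT\sum\nolimits_jF_j\Big\|^2\le C\sum\nolimits_jM_j^{-1}w_j^2\|F_j\|_h^2\qquad\text{if }\supp\hat F_j\subset B_{2^{j+3}} .
\end{equation}

\subsection{Estimate of the error term}
We pass from $\cR^0$ to $\cR_{\rm fr}\Phi^0$ by three replacements in the $j$-th summand. For each we bound $w_j\|F_j\|_h$, where $F_j$ is the change. By \eqref{eq:W}, the wave factor contributes $\g^{-1}e^{-|\rho_j|/3}$, and it absorbs the powers of $\ang{2^jx}$ that occur.

First replace $S_jU(x)$ by $\na S_jU(0)x$, and $\na S_{j-1}\Phi(x)$ by $\na S_j\Phi(0)$. Let
\[
d_j=\sum\nolimits_i2^{-|i-j|/2}(\g^{-1}e^{-|\rho_i|}+\delta c_i),\qquad\text{so that}\quad\sum\nolimits_jd_j^2\les\g^{-1}.
\]
By \eqref{eq:R2}, \eqref{eq:R3} and \eqref{eq:W}, for $\Psi=U$ and for $\Psi=H_j^{-1}\Theta$,
\[
2^{-j}|\na^2S_j\Psi|+|\na\D_j\Psi|\les d_jH_j^{-1/3}\ang{2^jx}.
\]
Since $H^{-1/3}\les e^{|\rho|/3}$, this replacement costs $O(\g^{-1}d_j)$.

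Next replace $\pa_1S_jU_1(0)$ and $\pa_2S_j\Theta(0)$ by $A_j$ and $G_j$. By \eqref{eq:origin} and Lemma \ref{lem:match}, this costs
\[
O\Big(\g^{-1}e^{-|\rho_j|/3}\big(\g^{-1}+\sqrt\g\,\delta\rho_*\mathbf 1_{|\rho_j|>\rho_*}\big)\Big).
\]

Finally replace the numbers $A_j,G_j$ by the multipliers $A,G$. By Lemma \ref{lem:symbol} this costs $O(\g^{-2}e^{-|\rho_j|/3})$. By \eqref{eq:Rfr}, the same bound holds for $\D_j\cR_{\rm fr}\Phi^0$ itself. Summing with \eqref{eq:sum},
\[
\|M^{-1/2}\cT\cR^0\|\les\g^{-3/2}+\delta\rho_*e^{-\rho_*/3}=o(\delta).
\]

\subsection{Estimates of $I_1,I_2,I_3$}
By \eqref{eq:coef} and $2-Q\le C_0e^{-\rho}$,
\begin{equation}\label{eq:loop}
\sup\nolimits_jM_j^{-1/2}\|\na S_jU\|_\infty+\sup\nolimits_j\|\na\D_jU\|_\infty\le C\Lambda^{-1/2}+o(1).
\end{equation}
Lemma \ref{lem:LP}(iii) therefore bounds the contribution of $I_1$ by $(C\Lambda^{-1/2}+o(1))\delta$. The same bound for $I_3$ follows from \eqref{eq:aM} and Lemma \ref{lem:comm}.

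In $I_2$, the diagonal terms $\D_j\td U_i\,\pa_iS_{j-1}U_i$ obey this bound too, by \eqref{eq:sum} and \eqref{eq:loop}. The terms $\D_j\td U_1\,\pa_1S_{j-1}(U_2,\Theta)$ contribute $o(\delta)$ by \eqref{eq:coef}.

The other terms contain $\td U_2$ without the factor $\e$. Put $G^{(j)}=S_{j-4}(h^2)$. Since $x\cdot\na h^2=-\g^{-1}Q(\rho_x)h^2$ and $Q\les M^{-1}$, we have
\begin{equation}\label{eq:Gj}
|G^{(j)}-H_l^2|+2^{-j}|\na G^{(j)}|\les\g^{-1}H_l^2,\qquad|h^2-G^{(j)}|\les\g^{-1}M_j^{-1}(2^j|x|)^{-1/2}h^2,
\end{equation}
with $l$ as in Lemma \ref{lem:coef}. Together with \eqref{eq:coef}, this gives
\[
|\pa_2S_{j-1}U_1|+h^{-1}|\pa_2S_{j-1}\Theta-G^{(j)}|\lea\g^{-1}h^{1/2}.
\]
Interpolating the two bounds in \eqref{eq:R1} gives $M_j^{-1/2}w_j\|h^{1/2}\D_j\td U_2\|_2\le\nu^{1/2}\delta c_j$. So the products of $\D_j\td U_2$ with these two coefficients contribute $\lea\g^{-1/2}\delta$. What remains of $I_2$ is the third component
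\[
\sum\nolimits_j[w,G^{(j)}]\D_j\td U_2-\sum\nolimits_j(h^2-G^{(j)})\D_jz_2 .
\]
The $j$-th commutator has spectrum in $|\xi|\asymp2^j$. By \eqref{eq:Gj}, it is $O(\g^{-1}w_jh^2)$ times the maximal function of $\D_j\td U_2$. By \eqref{eq:R1}, the first sum thus contributes $\les\g^{-1}(\sup M)^{1/2}\delta\les\g^{-1/2}\delta$.

Divide the second sum by $h$, and view it as an operator applied to $hM^{-1}z_2$. By \eqref{eq:Gj}, its kernel is bounded by a constant times
\[
\frac1\g\frac{h(x)}{h(x')}\sum_j(2^j|x|)^{-1/2}2^{2j}\ang{2^j(x-x')}^{-3}\les\frac1\g\frac{h(x)}{h(x')}\,|x|^{-1/2}|x-x'|^{-3/2}.
\]
By Lemma \ref{lem:comm} and \eqref{eq:ball}, it contributes $O(\g^{-1}\delta)$. This proves Theorem \ref{thm:source}. \qed

\subsection{Sharp decay and proof of Theorem \ref{thm:profile}}
Let $(\bar U,\bar\Theta)\in C^{K-2}$ be given by Theorem \ref{thm:fix}. In this subsection constants may depend on $\g$. By \eqref{eq:coef}, $\pa_2\bar\Theta(0)>0$. Differentiating the equation for $\bar\Theta$ at $0$ gives $\pa_2\bar U_2(0)=-2$, so $\na\bar U(0)=\diag(2,-2)$ by parity. We prove \eqref{eq:decay} for all $n\le m+4$.

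By Lemma \ref{lem:coef}, $|\na\bar U|\les\ang x^{-2/(3\g)}$. So the trajectories of $\bar V=\g x+\bar U$ issued from a large circle cover its exterior and satisfy $|X(s)|\asymp e^{\g s}$, and $\na\bar U$ is uniformly integrable along them. The equations
\[
(\bar V\cdot\na+2)\pa_i\bar\Theta=-\pa_i\bar U\cdot\na\bar\Theta,\qquad(\bar V\cdot\na+1)\bar\Omega=\pa_1\bar\Theta
\]
give $|\na\bar\Theta|\les\ang x^{-2/\g}$ and $|\bar\Omega|\les\ang x^{-1/\g}$. By Liouville's theorem, $\bar U$ is the Biot--Savart integral of $\bar\Omega$ with the value of the kernel at $x=0$ subtracted. Hence $|\bar U|\les\ang x^{1-1/\g}$.

For the solution \eqref{eq:ansatz}, this says that $\bar u,\bar\theta,\na\bar\theta$ and $\bar\om=\curl\bar u$ stay bounded as $t\to T$, locally in $\R^2\setminus\{0\}$. There we also have $|\na\bar u|\les\tau^{-1/3}$. We claim that $\na^n(\bar u,\bar\theta)$ stays bounded in $L^p_{\rm loc}(\R^2\setminus\{0\})$ for all $p<\infty$ and $n\le K-3$. For $n=1$ this is the local Calder\'on--Zygmund estimate.

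Assume the claim up to order $n-1$. Near a given $x_0\ne0$ and for $t$ close to $T$, take a cutoff $\chi\ge0$ that shrinks fast enough to have $(\pa_t+\bar u\cdot\na)\chi\le0$. Let $Z=\|\chi\na^{n-1}\bar\om\|_p+\|\chi\na^n\bar\theta\|_p$. Then $\|\chi\na^n\bar u\|_p\les1+Z$. In the differentiated equations for $\bar\om,\bar\theta$, the terms of top order are
\[
\na\bar u\,\na^{n-1}\bar\om,\qquad\na\bar u\,\na^n\bar\theta,\qquad\na\bar\theta\,\na^n\bar u,\qquad\na^n\bar\theta .
\]
The others are bounded in $L^p$ by H\"older's inequality. Thus $Z'\les\tau^{-1/3}(1+Z)$, and the claim follows. Sobolev embedding bounds $K-4=m+4$ derivatives on the unit circle, uniformly in $t$. By scaling, this is \eqref{eq:decay}. \qed

\section{Solvability of the linearized evolution}\label{sec:time}

We keep the variables \eqref{eq:rescale}, and $\Phi=(U,\Theta)$ is now the exact profile. The Euler equations have no symmetry in $x_2$, so from now on we impose only the parities in $x_1$. Let $\cX$ be the space of $Z=(\td u,\td\theta)\in\dot H^\sigma\cap\dot H^m$ with $\dv\td u=0$ and $Z(0)=0$. Equations in $\cX$ hold modulo constants. In the time $s=-\log\tau$, we consider
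\begin{equation}\label{eq:lin}
\pa_sZ+\cL_\Phi Z+\PP(\td v\cdot\na Z)=F,\qquad\cL_\Phi Z\teq\PP\big[V\cdot\na Z+\mathsf NZ+\td u\cdot\na\Phi\big].
\end{equation}

\begin{thm}[\bf Decaying solutions]\label{thm:lin}
There are $c_*\in(0,10^{-2})$ and $\delta_*,C_*>0$ with the following property. Let $s_0\in\R$, let $\td v$ be divergence-free with $\sup_s\|\td v\|_{\cX}\le\delta_*$, and let $e^{c_*s}F\in L^2(s_0,\infty;\cX)$. Then \eqref{eq:lin} has a solution on $[s_0,\infty)$ with
\[
\|e^{c_*s}Z\|_{L^2\cX}+\|e^{c_*s}Z\|_{L^\infty\cX}\le C_*\|e^{c_*s}F\|_{L^2\cX}.
\]
\end{thm}

The value $Z(s_0)$ is not prescribed.

\begin{proof}
{\bf Step 1: reduction modulo compact operators.}
Define $M,w$ with $m$ in place of $K$. Let $\zeta(\rho_x)$ increase slowly from $0$ to $1$ inside the region $h\le\g^{-4}$. Let $h_1\ge h$ solve the equation in \eqref{eq:H1}, with $h_1=h$ where $\zeta=0$. Then $h_1$ satisfies \eqref{eq:H1} and is bounded below. Define $\cT,\cB,\cL$ with $h_1$, so that $\cT:\cX\to\cH$ is an isomorphism. By Lemma \ref{lem:coef}, $U+\td v$ satisfies \eqref{eq:H2} if $\delta_*$ is small. We claim that
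\begin{equation}\label{eq:dec}
\mathsf L\teq\cT\cL_\Phi\cT^{-1}=\cL+\cE+\cC,\qquad\|M^{-1/2}\cE\|\lea\g^{-1/2},\qquad\cC\text{ compact}.
\end{equation}

With constants depending on $\g$, we have
\begin{equation}\label{eq:prod}
\|[w,v\cdot\na]Z\|_2\les\|v\|_{\cX}\|Z\|_{\cX},\qquad\|w(\psi Z)\|_2\les\sum\nolimits_{n\le m}\|\ang x^n\na^n\psi\|_\infty\|Z\|_{\cX}.
\end{equation}
The first bound follows from Lemma \ref{lem:LP}. For the second, such $\psi$ multiply $\dot H^{\sigma-1}\cap\dot H^{m-1}$ by Hardy's inequality, since $0<\sigma-1<1$. We apply this to $\na(\psi Z)$, writing
\begin{equation}\label{eq:avg}
Z(x)=x\cdot\int_0^1\na Z(tx)\,dt ;
\end{equation}
the averaging operator is bounded on $\dot H^r$ for $r>0$.

At high frequencies $w$ is a multiple of $|\xi|^m$. For coefficients in $C_c^\infty$, the Leibniz rule and Rellich's theorem show that
\[
Z\mapsto[w,U\cdot\na]Z-m\,\pa_iU_j\,\pa_i\pa_j\D^{-1}wZ,\qquad Z\mapsto w(\td u\cdot\na\Phi)-(w\td u)\cdot\na\Phi
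\]
are compact from $\cX$ to $L^2$. By \eqref{eq:decay}, \eqref{eq:prod} and approximation, this holds for the actual profile. Now compute as in Section \ref{sec:source}, with $\mathsf h_1=\diag(1,1,h_1)$. Up to a compact operator and an operator of norm $O(\g^{-1})$, we find $\mathsf L-\cL=\PP\cE_0$, where
\[
\cE_0z=\mathsf h_1^{-1}\big[m\,\pa_iU_j\,\pa_i\pa_j\D^{-1}(\mathsf h_1z)+z_1\pa_1\Phi+z_2\big(\pa_2\Phi-(0,0,h^2)\big)\big]+(0,0,\tfrac a2z_3).
\]
By \eqref{eq:coef}, $\|\cE_0\|\lea1$. Its coefficients vanish at infinity, so its composition with a bounded frequency cutoff on the left is compact. Beyond such a cutoff $M\ge\g$. This proves \eqref{eq:dec}. We fix $\g$ large, and from now on all constants may depend on it.

\smallskip\noindent{\bf Step 2: choice of $c_*$.}
Adding $i\omega$ to $\cA$, with $\omega\in\R$, does not change $\mathrm{Re}\ang{\cA z,\cS z}$. So Proposition \ref{prop:carl} and \eqref{eq:dec} give, for $|c|<10^{-2}$,
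\begin{equation}\label{eq:semi}
\|(\cA+i\omega)z\|+\|z\|\les\|(\mathsf L-c+i\omega)^*z\|+\|\cC^*z\|.
\end{equation}
Hence $(\mathsf L-c+i\omega)^*$ has closed range and finite-dimensional kernel. The kernel is trivial for large $|\omega|$. Otherwise there are unit vectors $z_n$ in it with $|\omega_n|\to\infty$. By \eqref{eq:semi}, $(\cA+i\omega_n)z_n$ is bounded, so $z_n\rightharpoonup0$ and $\cC^*z_n\to0$, which contradicts \eqref{eq:semi}.

On a connected open subset of the semi-Fredholm domain of a closed operator, the nullity is constant outside a set of isolated points \cite[Theorem IV.5.31]{K}. We can therefore choose $c_*\in(0,10^{-2})$ so that $\mathsf L-c_*+i\omega$ is surjective for all $\omega\in\R$.

\smallskip\noindent{\bf Step 3: the space-time estimate.}
Extend $\td v,F$ by zero to $s\in\R$. Let
\[
\mathsf P_{\td v}=\pa_s-c_*+\mathsf L+\cT\PP(\td v\cdot\na)\cT^{-1}.
\]
By \eqref{eq:prod}, it equals $\mathsf P_0+\PP(\td v\cdot\na)$ up to an operator of norm $O(\delta_*)$. Let $\cV=\{z\in\cH:\ang x\na z\in L^2\}$. This dense subspace is invariant under the group generated by $\cD-N$, by \eqref{eq:decay}, so it is a core for $\cA$. Since $\cS$ does not depend on $s$, the proof of Proposition \ref{prop:carl} applies with $\pa_s$ added to $\cA$ and $U+\td v$ in place of $U$. For $z\in C_c^1(\R;\cV)$ it gives
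\begin{equation}\label{eq:st}
\|z\|_{L^2\cH}\les\|\mathsf P_{\td v}^*z\|_{L^2\cH}+\|\cC^*z\|_{L^2\cH}.
\end{equation}
By compactness we may replace the last term by a finite sum $\sum_n\|\ang{z,f_n}\|_{L^2(\R)}$, with $f_n\in\cV$.

Given $\e'>0$, there are bounded measurable maps $z_n:\R\to\cV$ with $\|(\mathsf L-c_*+i\omega)z_n(\omega)-f_n\|\le\e'$. Indeed, take $z_n=f_n/(i\omega)$ for large $|\omega|$, and use Step 2 to choose $z_n$ piecewise constant elsewhere. Plancherel's theorem in $s$ gives
\[
\|\ang{z,f_n}\|_{L^2}\le\e'\|z\|_{L^2\cH}+C_{\e'}\|\mathsf P_0^*z\|_{L^2\cV'}\le(\e'+C_{\e'}'\delta_*)\|z\|_{L^2\cH}+C_{\e'}\|\mathsf P_{\td v}^*z\|_{L^2\cH},
\]
where we used $|\td v|\les\delta_*|x|$. Choosing $\e'$ and then $\delta_*$ small removes the last term of \eqref{eq:st}.

By duality, $\mathsf P_{\td v}z=e^{c_*s}\cT F$ has a solution with the required $L^2\cH$ bound. This is a transport equation with Lipschitz field and $L^2$ right side, so the energy identity gives the $L^\infty\cH$ bound. Take $Z=e^{-c_*s}\cT^{-1}z$.
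\end{proof}

\section{Finite energy blowup for 3D Euler}\label{sec:lift}

In this section we prove Theorem \ref{thm:blowup}. We work in the physical variables of \eqref{eq:bous}, for $\tau=e^{-s}\le\tau_0=e^{-s_0}$, and identify functions with their rescalings by \eqref{eq:ansatz} and \eqref{eq:rescale}.

\subsection{Equations and norms}
Let $\varrho=r^2/R^2=1+2(x_2+Y)/R$. The axisymmetric Euler equations say that $ru^\phi$ is transported, and that $\om^\phi/r$ is transported with source $r^{-4}\pa_z(ru^\phi)^2$. In the variables \eqref{eq:coord} they read
\begin{equation}\label{eq:E}
\begin{gathered}
(\pa_t+v^E\cdot\na)\om^E=\varrho^{-2}\pa_1\theta^E,\qquad(\pa_t+v^E\cdot\na)\theta^E=0,\\
v^E=\na^\perp\cG\om^E-\dot Ye_2 .
\end{gathered}
\end{equation}
Here $\cG$ is the inverse of $\D_R=\varrho^{-1}\pa_1^2+\pa_2^2$ given by the Biot--Savart law. The case $R=\infty$ is \eqref{eq:bous} in a moving frame. Let $g$ be odd in $x_1$ and supported in $B_8$. The energy identity, Poincar\'e's inequality and interior regularity give
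\begin{equation}\label{eq:G}
\|\cG g\|_{H^{\ell+2}(B_9)}\les\|g\|_{H^\ell},\qquad0\le\ell\le m,
\end{equation}
uniformly for $100\le R\le\infty$ and $|Y|\le1$.

Let $\|g\|_\tau$ be the $\dot H^{\sigma-1}\cap\dot H^{m-1}$ norm of $\tau g(\tau^\g\cdot)$, that is,
\[
\|g\|_\tau=\tau^{1/3}\|g\|_{\dot H^{\sigma-1}}+\tau^{1+\g(m-2)}\|g\|_{\dot H^{m-1}} .
\]
Then $\|Z\|_{\cX}\asymp\|\na\td u\|_\tau+\tau\|\na\td\theta\|_\tau$ and $\tau\|gg'\|_\tau\les\|g\|_\tau\|g'\|_\tau$.

Fix smooth radial cutoffs $\chi,\chi_1$, with $\chi=1$ on $B_2$, $\supp\chi\subset B_3$, $\sqrt\chi$ smooth, $\chi_1=1$ on $B_5$ and $\supp\chi_1\subset B_6$. By \eqref{eq:decay}, for $g=\na\bar u$ and $g=\tau\na\bar\theta$,
\begin{equation}\label{eq:bar}
\|g\|_\tau+\|x_i\pa_jg\|_\tau\les1,\qquad\|\chi_1x_2g\|_\tau+\|(1-\chi)g\|_\tau\les\tau^{1/3}.
\end{equation}
Also, $(\bar u,\bar\theta)$ is uniformly bounded in $C^{m+2}$ on compact subsets of $\R^2\setminus\{0\}$.

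\subsection{Fixed point map}
Let $\delta_s=\delta_0e^{-c_*(s-s_0)}$. We choose in turn $C_1$ large, $R$ large, $\delta_0$ small, and $s_0$ so large that $\tau_0^{1/3}\ll\delta_0$. Implicit constants do not depend on these choices. Consider the triples $(Z,\td v,Y)$, with $Z=(\td u,\td\theta)$ and $(\td v,0)$ valued in $\cX$, such that
\begin{equation}\label{eq:set}
\begin{gathered}
\|\delta_s^{-1}Z\|_{L^2\cX}+\|\delta_s^{-1}Z\|_{L^\infty\cX}\le1,\qquad\|\pa_s\cT Z\|_{\cV'}\le1,\\
\|\na\td v\|_\tau\le C_1\delta_s,\qquad|\dot Y|\le\tau^{-1/3},\qquad Y|_{\tau=0}=0 .
\end{gathered}
\end{equation}
Set $\na^\perp\psi=\bar u+\td u$ with $\psi(0)=0$, and
\[
\om=\D\psi,\qquad\theta=\bar\theta+\td\theta,\qquad v=\bar u+\td v,\qquad D_t=\pa_t+v\cdot\na .
\]
We will solve the planar system
\begin{equation}\label{eq:model}
D_t\om=\pa_1\theta+\chi_1(\varrho^{-2}-1)\pa_1\theta,\qquad D_t\theta=0,
\end{equation}
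cut off its solution, and arrange that $v=v^E$ on $B_5$.

\smallskip\noindent{\bf Cutoff.}
Choose a constant $\theta_*\asymp\delta_0\tau_0^{-4/3}$ so that \eqref{eq:set} implies $|\theta|\le\theta_*/2$ on $B_3$ at $s=s_0$. Put
\[
\om^E=\chi\om+\om^e,\qquad\theta^E=\chi(\theta-\theta_*)+\theta^e,
\]
where $\om^e,\theta^e$ vanish at $s=s_0$ and solve
\[
D_t\theta^e=-(\theta-\theta_*)v\cdot\na\chi,\qquad D_t\om^e=-\om\,v\cdot\na\chi+\chi_1\varrho^{-2}\big(\pa_1\theta^e+(\theta-\theta_*)\pa_1\chi\big).
\]
Since $|v|\les\tau^{-1/3}$ on $B_6$, these functions stay supported in $1<|x|<4$, where $\bar u$ is regular. Let $N_1=\|\om^e\|_\tau$ and $N_2=\tau\|\na\theta^e\|_\tau$. The Sobolev estimates for transport equations \cite[Chapter 3]{BCD} give
\[
\pa_sN_1\le\big(-\tfrac13+O(C_1\delta_s)\big)N_1+O(N_2+\delta_s),\qquad\pa_sN_2\le\big(-\tfrac43+O(C_1\delta_s)\big)N_2+O(\delta_s).
\]
Hence $N_1+N_2\les\delta_s$.

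\smallskip\noindent{\bf New velocity and shift.}
We write $\cG\om^E=\chi_1\psi+\cG g_1+\cG g_2$, where
\[
g_1=\chi(1-\varrho^{-1})\pa_1^2\psi,\qquad g_2=\om^E-\D_R(\chi_1\psi)-g_1 .
\]
The function $g_2$ is supported in $1\le|x|\le6$. By \eqref{eq:bar} and $|Y|\les\tau^{2/3}$,
\begin{equation}\label{eq:g}
\|g_1\|_\tau\les R^{-1}\|Z\|_{\cX}+\tau^{1/3},\qquad\|g_2\|_\tau\les\delta_s .
\end{equation}
Define $u^{(i)}=\na^\perp\big(\chi_1(\cG g_i-x_1\pa_1\cG g_i(0))\big)$, and
\[
\td v_{\rm new}=\td u+u^{(1)}+u^{(2)},\qquad\dot Y_{\rm new}=-\pa_1\cG(g_1+g_2)(0),\qquad Y_{\rm new}|_{\tau=0}=0 .
\]
By parity $u^{(i)}(0)=0$. By \eqref{eq:G}, $\|\na u^{(i)}\|_\tau\les\|g_i\|_\tau$ and $|\dot Y_{\rm new}|\les\delta_s\tau^{-1/3}$. So $\td v_{\rm new}$ and $Y_{\rm new}$ satisfy \eqref{eq:set}. If they equal $\td v$ and $Y$, then $v=v^E$ on $B_5$.

\smallskip\noindent{\bf New perturbation.}
Let $u'=u^{(1)}+u^{(2)}$. The expression $\mathsf Q=\curl(\td v\cdot\na\td u)-\td v\cdot\na\curl\td u$ is bilinear in $\na\td v$ and $\na\td u$. If $\td v=\td v_{\rm new}$, then \eqref{eq:model} is equivalent to \eqref{eq:lin}, where $F$ is the rescaling of the force $(F_u,F_\theta)$ determined by $\dv F_u=0$ and
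\[
\curl F_u=\mathsf Q-u'\cdot\na\bar\om+\chi_1(\varrho^{-2}-1)\pa_1\theta,\qquad F_\theta=-u'\cdot\na\bar\theta .
\]
No constant is lost in the equation for $\theta$, since all its terms vanish at $x=0$. We use these formulas to define $F$ for every triple, and claim that
\begin{equation}\label{eq:F}
\|F\|_{\cX}\asymp\tau\|\curl F_u\|_\tau+\tau^2\|\na F_\theta\|_\tau\les R^{-1}\|Z\|_{\cX}+C_1\delta_s^2+\tau^{1/3}.
\end{equation}
The terms $\mathsf Q$ and $\chi_1(\varrho^{-2}-1)\pa_1\theta$ obey this by the product estimate and \eqref{eq:bar}. By \eqref{eq:avg} and \eqref{eq:bar}, the terms with $u^{(1)}$ are $O(\|g_1\|_\tau)$, and we use \eqref{eq:g}. We split $u^{(2)}$ with a cutoff. On $B_{1/2}$ it is $O(\delta_s\tau^{-1/3})$ in $C^{m+1}$ by interior regularity, so by \eqref{eq:avg} and \eqref{eq:bar} it contributes $O(\delta_s\tau^{2/3})$. Outside $B_{1/4}$ the functions $\bar\om,\bar\theta$ are regular, and it contributes $O(\delta_s\tau)$. This proves \eqref{eq:F}.

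It follows that $\|\delta_s^{-1}F\|_{L^2\cX}\les R^{-1}+C_1\delta_0+\tau_0^{1/3}/\delta_0$, which is as small as we wish. By Theorem \ref{thm:lin}, equation \eqref{eq:lin} has a solution $Z_{\rm new}$ satisfying \eqref{eq:set}; the bound on the time derivative follows from the equation. These solutions form a convex set.

\subsection{Proof of Theorem \ref{thm:blowup}}
Give the set \eqref{eq:set} the weak-$*$ topology in $Z,\td v$ and the uniform topology in $Y$. It is convex, compact and metrizable. Along a convergent sequence, the bounds on time derivatives make $Z$, $Z_{\rm new}$, $\om^e$ and $\theta^e$ converge locally uniformly with their first spatial derivatives. The field $\td v$ enters every equation linearly. Hence the set-valued map
\[
(Z,\td v,Y)\mapsto(Z_{\rm new},\td v_{\rm new},Y_{\rm new})
\]
has closed graph, and by \cite{Gl} it has a fixed point.

At the fixed point \eqref{eq:model} holds, $v=v^E$ on $B_5$, and $\om^E,\theta^E$ are supported in $B_4$. So they solve \eqref{eq:E}. At $s=s_0$ we have $\om^E\in H^{m-1}$, and we set
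\[
ru^\phi=\sqrt{R^3\chi\,(\theta_*-\theta)}\in H^m .
\]
Transporting $ru^\phi$ by $v$ preserves \eqref{eq:coord}. We obtain an $H^m(\R^3)$ solution of \eqref{eq:euler} on $[0,T)$, with $T=\tau_0$, whose vorticity is compactly supported away from the axis. The estimates above give
\[
\|\om^E-\bar\om\|_\tau+\tau\|\na(\theta^E-\bar\theta)\|_\tau\les\delta_s .
\]
Since $\dot H^{\sigma-1}\cap\dot H^{m-1}$ embeds in $C^k$, this implies \eqref{eq:conv}. In particular $\pa_2\theta^E(t,0)\asymp\tau^{-2}$ as $t\to T$, while $ru^\phi$ is bounded. So the vorticity blows up at time $T$. Taking $R=\infty$ gives the statement for \eqref{eq:bous}. \qed

\appendix
\section{Basic commutator estimates}\label{app}

Throughout, $\mathsf f>0$ is radial with $|x\cdot\na\log\mathsf f|\le\varsigma\le\frac18$, and $U$ is Lipschitz and divergence-free.

\begin{lem}\label{lem:comm}
For $|p|\le1$, the following bounds hold for operator norms on $L^2$:
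\[
\|\mathsf f^{-1}M^p\mathsf f-M^p\|\le C\varsigma\g^{-1}\sup M^p,\qquad\|[U\cdot\na,M^p]\|\le C\g^{-1}\|\na U\|_\infty\sup M^p .
\]
Moreover, the kernel $\frac{\mathsf f(x)}{\mathsf f(x')}|x|^{-1/2}|x-x'|^{-3/2}$ defines an operator of norm at most $C$.
\end{lem}

\begin{proof}
Let $\mathsf k\ge0$ be a rotation invariant kernel, homogeneous of degree $-2$. By Schur's test with $|x|^{-1}$, its norm is at most $\int\mathsf k(e_1,x')|x'|^{-1}dx'$. We have $\mathsf f(x)/\mathsf f(x')\le t^{\varsigma}$, where $t=\max(\frac{|x|}{|x'|},\frac{|x'|}{|x|})$. This gives the last assertion.

Let $\mathsf a=\g^{-1}\sup M^p$. Then $|\xi|^n|\na_\xi^nM^p|\le C_n\mathsf a$ for $n\ge1$. So $M^p$ is a constant plus convolution with a Schwartz function bounded by $C\mathsf a|x|^{-2}$. The first operator therefore has kernel bounded by $C\varsigma\mathsf a|x-x'|^{-2}t^{1/8}\log t$, and the same test applies.

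For the second operator we claim
\[
\|\D_j[U\cdot\na,M^p]\D_i\|\le C\mathsf a\|\na U\|_\infty(1+|i-j|)2^{-|i-j|}.
\]
Subtract the constant $M_i^p$ from $M^p$. For $|i-j|\le5$, use the kernel of the commutator. Otherwise use $\|\D_j(U\cdot\na)\D_i\|\le C2^{-|i-j|}\|\na U\|_\infty$, which holds because $\dv U=0$. Summing the claim completes the proof.
\end{proof}

\begin{lem}\label{lem:LP}
The following hold with constants depending only on $k$.
\begin{enumerate}
\item[(i)] For $\mathsf m=M^p$ or $M^pw$ with $|p|\le1$, we have $\|\mathsf f\,\mathsf mg\|_2^2\asymp\sum_j\mathsf m_j^2\|\mathsf f\D_jg\|_2^2$.
\item[(ii)] If $\supp\hat g_j\subset B_{2^{j+3}}$ and $|p|\le1$, then $\|\mathsf fM^pw\sum_jg_j\|_2^2\le C\sum_jM_j^{2p}w_j^2\|\mathsf fg_j\|_2^2$.
\item[(iii)] The function $I=w\sum_jS_jU\cdot\na\D_jg-U\cdot\na wg$ satisfies
\[
\|\mathsf fM^{-1/2}I\|_2\le C\big(\sup\nolimits_jM_j^{-1/2}\|\na S_jU\|_\infty+\sup\nolimits_j\|\na\D_jU\|_\infty\big)\|\mathsf fwg\|_2 .
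\]
\end{enumerate}
\end{lem}

\begin{proof}
The weight $\mathsf f^2$ belongs to the Muckenhoupt class $A_2$ with an absolute constant. So the maximal, Mikhlin and Littlewood--Paley inequalities hold uniformly on $L^2(\mathsf f^2)$; see \cite{Ku}. Since $|\xi|^n|\na^n\mathsf m|\le C_n\mathsf m$, this gives (i). Part (ii) follows from (i) and Young's inequality, because $M_j^pw_j$ at least doubles from $j$ to $j+1$. For (iii), write
\[
I=\sum_j[w,S_{j-4}U\cdot\na]\D_jg+w\sum_j(S_j-S_{j-4})U\cdot\na\D_jg-\sum_j(U-S_{j-4}U)\cdot\na\D_jwg .
\]
The $j$-th commutator has spectrum in $|\xi|\asymp2^j$. It is bounded by $Cw_j\|\na S_{j-4}U\|_\infty$ times the maximal function of $\D_jg$, so (i) applies. The second sum is covered by (ii). For the third, $\dv U=0$ gives
\[
\|\mathsf f\D_i\big((U-S_{j-4}U)\cdot\na\D_jwg\big)\|_2\le C2^{-|i-j|}\sup\nolimits_n\|\na\D_nU\|_\infty\|\mathsf f\D_jwg\|_2,
\]
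and we sum using (i).
\end{proof}

\end{document}
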